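\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}
\newtheorem{limitlemmalet}[theoremlet]{Limit Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{definitionnonum}{Definition}
\newtheorem*{remarknonum}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rd}{g_{\mathrm{rd}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title{Stability, Instability and Dimension Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

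\begin{abstract}
We prove that diffeomorphism stability for noncollapsing sequences of closed Riemannian $n$--manifolds with a lower sectional curvature bound holds if and only if $n\leq 6$. Piecewise linear stability holds in every dimension. The counterexamples come from metrics on exotic $7$--spheres with sectional curvature $\geq 1$ and diameter arbitrarily close to $\pi$.
\end{abstract}

\maketitle

Write $\mathcal{M}_{k,v}^{D}(n)$ for the class of closed Riemannian $n$--manifolds $M$ with
\begin{equation*}
\sec M\geq k,\qquad \mathrm{vol}\,M\geq v>0,\qquad \mathrm{diam}\,M\leq D.
\end{equation*}
This class is precompact in the Gromov--Hausdorff topology. By Perelman's Stability Theorem, the members of a convergent sequence in it are eventually homeomorphic to the limit (\cite{Per}, \cite{Kap}). The class also has finitely many diffeomorphism types. For $n\neq 4$ this is due to Grove, Petersen, and Wu and to Perelman (\cite{GPW}, \cite{Per}), and for $n=4$ to Pro and Wilhelm (\cite{PW4}). Finiteness does not prevent two smooth types from accumulating at the same limit, so it leaves open the

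\bigskip

\noindent \textbf{Diffeomorphism Stability Question.} \emph{(see \cite{GW}, \cite{PW4}) Does every Gromov--Hausdorff convergent sequence in $\mathcal{M}_{k,v}^{D}(n)$ have an eventually constant diffeomorphism type?}

\bigskip

We say that \textbf{Diffeomorphism Stability holds in dimension} $n$ if the answer is yes for all $k$, $v$, and $D$. For $n\leq 3$ this follows from Perelman's theorem. Pro and Wilhelm proved it for $n=4$, and deduced their finiteness theorem from it (\cite{PW4}). Positive answers in higher dimensions have required extra hypotheses. For instance, Kuwae, Machigashira, and Shioya treat limits whose points are all $(n,\delta)$--strained (\cite{KMS}), Pro and Wilhelm treat limits that are singular only along smoothly and isometrically embedded manifolds of codimension $\leq 3$ (\cite{PW3}), and Flower treats Reifenberg limits under a stronger curvature bound (\cite{Flo}). We settle the question in all remaining dimensions.

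\begin{theoremlet}\label{main}
Diffeomorphism Stability holds in dimension $n$ if and only if $n\leq 6$.
\end{theoremlet}

The positive half comes from a statement that has no restriction on the dimension. Smooth manifolds are given the PL structures of their smooth triangulations.

\begin{theoremlet}\label{PL}
For every $n$, all but finitely many members of a Gromov--Hausdorff convergent sequence in $\mathcal{M}_{k,v}^{D}(n)$ are PL homeomorphic to one another.
\end{theoremlet}

What is new here is the range $n\geq 5$. For $n=4$ we rely on \cite{PW4}. The negative half of Theorem \ref{main} comes from

\begin{theoremlet}\label{spindle}
There is an $a\in (0,1)$ with the following property. Every smooth homotopy $7$--sphere has a sequence of metrics with $\sec \geq 1$ that converges to the spherical suspension of the round $6$--sphere of radius $a$. Along this sequence the volumes tend to $a^{6}\,\mathrm{vol}\,\Sp^{7}$ and the diameters tend to $\pi$.
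\end{theoremlet}

Grove and Shiohama proved that a closed manifold with $\sec \geq 1$ and $\mathrm{diam}>\frac{\pi}{2}$ is a topological sphere (\cite{GS}). Grove and Wilhelm showed that a positive answer to the Stability Question would make it a standard sphere (\cite{GW}). By Theorem \ref{spindle} that conclusion is false, even if $\frac{\pi}{2}$ is replaced by any number less than $\pi$. Theorem \ref{spindle} also strengthens the recent theorem of He, Liu, and Yau that every homotopy $7$--sphere has a metric of positive sectional curvature (\cite{HLY}), and its proof uses their ideas.

\section*{Outline of the Proof}

For Theorem \ref{PL}, fix a sequence $\{M_{\alpha}\}\subset \mathcal{M}_{k,v}^{D}(n)$, $n\geq 5$, with limit $X$, and set
\begin{equation*}
m:=n-3.
\end{equation*}
Kirby and Siebenmann showed that a single class in $H^{3}(X;\Z_{2})$ obstructs deforming Perelman's homeomorphism $M_{\alpha}\to M_{\beta}$ to a PL homeomorphism. This class vanishes for homeomorphisms that respect submersions with $3$--dimensional fibers. There need not be any submersion from $X$ to $\R^{m}$. We will find instead a continuous \emph{family} of local submersions, parameterized by a subset of $X$ that is large enough to detect $H^{3}(X;\Z_{2})$.

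\begin{definitionnonum}
A pair of points $p=(a_{p},a_{p}^{\prime})$ \textbf{$\delta$--strains} $x$ if the comparison angle $\tilde{\sphericalangle}(a_{p},x,a_{p}^{\prime})$ exceeds $\pi -\delta$. If $p$ and $q$ both $\delta$--strain $x$, set
\begin{equation*}
\Gamma_{x}(p,q):=\cos \sphericalangle \left( \uparrow_{x}^{a_{p}},\uparrow_{x}^{a_{q}}\right) .
\end{equation*}
\end{definitionnonum}

Let $G$ be the $m\times m$ matrix with $G_{ii}=1$ and $G_{ij}=-\frac{1}{2m}$ for $i\neq j$. Its eigenvalues and its row sums exceed $\frac{1}{2}$.

\begin{limitlemmalet}\label{limit}
There is a $C=C(n)\geq 1$ so that for every sufficiently small $\delta >0$ there are a compact $K\subset X$, a finite family $\cP$ of pairs, and continuous functions $W_{ip}:K\to [0,\infty)$, $1\leq i\leq m$, $p\in \cP$, with the following properties.
\begin{enumerate}
\item The restriction $H^{3}(X;\Z_{2})\to H^{3}(K;\Z_{2})$ is injective.
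\item The pair $p$ $\delta$--strains each point of the support of $W_{ip}$, and $\sum_{p}W_{ip}\leq C$.
\item For all $x\in K$ and all $i,j$,
\begin{equation*}
\Big\vert \sum_{p,q}W_{ip}(x)W_{jq}(x)\Gamma_{x}(p,q)-G_{ij}\Big\vert \leq C\delta .
\end{equation*}
\end{enumerate}
\end{limitlemmalet}

The local submersion at $x\in K$ has the components $\sum_{p}W_{ip}(x)\,\dist_{a_{p}}$. By treating the weights as extra coordinates, we will turn the whole family into one regular map on the product of $X$ and a flat torus. Perelman's theory applies to that map.

For Theorem \ref{spindle}, we hide an exotic gluing map in an arbitrarily small neighborhood of one tip of the suspension. The following result makes this possible. Here $\rd$ is the unit round metric.

\begin{theoremlet}\label{path}
For every orientation preserving diffeomorphism $\varphi$ of $\Sp^{6}$, there is a smooth path of metrics of positive sectional curvature from $\rd$ to $\varphi^{\ast}\rd$.
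\end{theoremlet}

Section \ref{why} deduces Theorem \ref{main} from Theorems \ref{PL} and \ref{spindle}, and Section \ref{notation} fixes notation. Part \ref{part1} proves Limit Lemma \ref{limit} and Theorem \ref{PL}. Part \ref{part2}, which can be read independently, proves Theorems \ref{path} and \ref{spindle}. One curvature computation is left to the appendix.

\begin{remarknonum}
Covers by disjoint families of strained sets, and the use of low dimensional fibers, are central to \cite{PW4}. Our cover is much softer, since it is only asked to carry a cohomology class. The quotient construction in Part \ref{part2} originates with Gromoll and Meyer \cite{GM}, and was developed in \cite{DPR} and \cite{Spe}. Lemmas \ref{connection} and \ref{flat} are versions of the two curvature estimates of \cite{HLY}. We include their proofs. In \cite{HLY} they are applied to two $7$--disks, whereas we apply them one dimension lower, to a path of connections on a trivial bundle.
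\end{remarknonum}

\section{Why Theorem \ref{main} Follows From Theorems \ref{PL} and \ref{spindle}}\label{why}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorems \ref{PL} and \ref{spindle}]
The space $PL/O$ is $6$--connected, so PL homeomorphic smooth manifolds of dimension $\leq 6$ are diffeomorphic (\cite{HM}, \cite{KM}, \cite{KS}). Thus Theorem \ref{PL} gives stability for $n\leq 6$.

Now let $n=7+j$ with $j\geq 0$, and let $\Sigma$ be an exotic $7$--sphere. Take the sequences that Theorem \ref{spindle} provides for $\Sigma$ and for $\Sp^{7}$, interlace them, and multiply by a fixed flat torus $T^{j}$. The result is a convergent sequence in some $\mathcal{M}_{0,v}^{D}(n)$.

It remains to recall why $\Sigma \times T^{j}$ is not diffeomorphic to $\Sp^{7}\times T^{j}$. Suppose that it is, with $j\geq 1$. After composing with a linear automorphism of $T^{j}$, the diffeomorphism induces the identity of $\pi_{1}=\Z^{j}$. It then lifts to a diffeomorphism $\Sigma \times T^{j-1}\times \R\to \Sp^{7}\times T^{j-1}\times \R$. Hence $\Sigma \times T^{j-1}$ and $\Sp^{7}\times T^{j-1}$ are $h$--cobordant. Since $\mathrm{Wh}(\Z^{j-1})=0$ (\cite{BHS}), the $s$--cobordism theorem makes them diffeomorphic. By induction $\Sigma$ is standard, a contradiction.
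\end{proof}

\section{Notations and Conventions}\label{notation}

We use the basic theory of Alexandrov spaces and strainers from \cite{BGP}. In Part \ref{part1} we adopt the following conventions.

\begin{enumerate}
\item We have $n\geq 5$ and, after rescaling, $k=-1$. By Perelman's theorem we may assume that there are homeomorphisms $h_{\alpha}:X\to M_{\alpha}$ whose distortions tend to $0$. In particular $X$ is a closed topological manifold. Points, pairs, and closed sets are lifted to $M_{\alpha}$ by $h_{\alpha}$.

\item We write $|xy|$ for distance, $\Uparrow_{x}^{A}$ for the set of directions of shortest paths from $x$ to $A$, and $\uparrow_{x}^{a}$ for one chosen element of $\Uparrow_{x}^{a}$.

\item A $(j,\delta)$--strainer for $x$ consists of $j$ pairs that $\delta$--strain $x$, such that any two points from different pairs make a comparison angle $>\frac{\pi}{2}-\delta$ at $x$.

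\item The symbol $O(\delta)$ denotes a quantity of norm at most $C(n)\delta$. The number $\delta$ is small in terms of $n$ alone.

\item Homology and cohomology are singular, with coefficients in $\Z_{2}$.
\end{enumerate}

\part{Piecewise Linear Stability}\label{part1}

In Section \ref{cover sect} we cover $X$ by $n+1$ disjoint families of open sets, the $j^{th}$ of which consists of $j$--strained sets. The last four families carry all of $H^{3}(X)$, and in Section \ref{limit sect} we build the functions $W_{ip}$ on their nerve. Section \ref{regular sect} converts these functions into a regular map, and Section \ref{KS sect} uses that map to kill the Kirby--Siebenmann obstruction.

\section{A Cover by Strained Sets}\label{cover sect}

Suppose $p$ $\delta$--strains $x$. The triangle inequality in $\Sigma_{x}$, and the bound $2\pi$ for perimeters there, give
\begin{equation}\label{opposite}
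\big\vert \sphericalangle (\uparrow_{x}^{a_{p}},u)+\sphericalangle (\uparrow_{x}^{a_{p}^{\prime}},u)-\pi \big\vert <\delta \quad \text{for all }u\in \Sigma_{x}.
\end{equation}
So any two choices of $\uparrow_{x}^{a_{p}}$ are within $2\delta$ of each other. It also follows that the matrix $\Gamma_{x}$ of a $(j,\delta)$--strainer is $I+O(\delta)$. The next lemma is standard.

\begin{lemma}\label{angles}
Let $p$ and $q$ $\delta$--strain $x\in X$. Let $y\to x$, where $y$ lies either in $X$, or in $M_{\alpha}$ with $\alpha \to \infty$. Then for all choices of directions,
\begin{equation*}
\limsup |\Gamma_{y}(p,q)-\Gamma_{x}(p,q)|\leq 6\delta .
\end{equation*}
\end{lemma}

\begin{proof}
Eventually both pairs $\delta$--strain $y$. Pass to a subsequence along which the segments from $y$ to $a_{p}$, $a_{p}^{\prime}$, and $a_{q}$ converge, and measure angles at $x$ with the limit segments. Angles are lower semicontinuous. Applied to $\sphericalangle (a_{p},y,a_{q})$ and to $\sphericalangle (a_{p}^{\prime},y,a_{q})$, this and (\ref{opposite}) show that every limit of $\sphericalangle (a_{p},y,a_{q})$ is within $2\delta$ of $\sphericalangle (a_{p},x,a_{q})$. Changing the two segments at $x$ costs at most $4\delta$.
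\end{proof}

\begin{lemma}[Covering Lemma]\label{cover}
Given $\varepsilon >0$, there are finite families $\cO_{0},\ldots ,\cO_{n}$ of open sets of diameter $<\varepsilon$ that together cover $X$ and have the following properties.
\begin{enumerate}
\item The members of each $\cO_{j}$ are pairwise disjoint.
\item Each $O\in \cO_{j}$ comes with a family $\cP_{O}$ of $j$ pairs that is a $(j,\delta)$--strainer for every point of $\bar{O}$.
\item If $p\in \cP_{O}$ and $q\in \cP_{O^{\prime}}$, possibly with $O=O^{\prime}$, then $\Gamma_{x}(p,q)$ varies by at most $14\delta$ over $x\in O\cap O^{\prime}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\leq l\leq n$, let $S_{l}$ be the set of points that are not $(l,\delta)$--strained. It has Hausdorff dimension $\leq l-1$ (\cite{BGP}, \S 10). Set $S_{0}=\emptyset$ and $S_{n+1}=X$. Along with the $\cO_{j}$, we construct the compact sets
\begin{equation*}
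R_{j}:=X\setminus \bigcup \left( \cO_{0}\cup \cdots \cup \cO_{j-1}\right)
\end{equation*}
so that the Hausdorff measures satisfy
\begin{equation}\label{measure}
\mathcal{H}^{l-j}(R_{j}\cap S_{l})=0\quad \text{for }j\leq l\leq n+1.
\end{equation}
This holds for $R_{0}=X$. For $j=n+1$ it says that $R_{n+1}$ is empty, so the families cover.

Assume (\ref{measure}) for some $j\leq n$. The case $l=j$ says that each point of $R_{j}$ is $(j,\delta)$--strained. Choose finitely many compact sets whose interiors cover $R_{j}$, each of which has a single $(j,\delta)$--strainer. Add to this list the closures of the sets from the earlier families, with their strainers. By Lemma \ref{angles} and compactness, there is an $r_{0}\in (0,\varepsilon)$ with the following property. For any two sets on the list and pairs $p,q$ from their strainers, $\Gamma(p,q)$ varies by at most $14\delta$ on each subset of their intersection of diameter $<r_{0}$.

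For $x\in R_{j}$, Eilenberg's inequality (\cite{Fed}, 2.10.25) and (\ref{measure}) show that for almost every $r$,
\begin{equation*}
\mathcal{H}^{l-j-1}\left( R_{j}\cap S_{l}\cap \{\dist_{x}=r\}\right) =0\quad \text{for all }l>j.
\end{equation*}
Cover $R_{j}$ by finitely many open balls $B_{1},B_{2},\ldots$ with such radii, each of diameter $<r_{0}$ and contained in one of the newly chosen compact sets. Let $\cO_{j}$ consist of the nonempty sets $B_{i}\setminus (\bar{B}_{1}\cup \cdots \cup \bar{B}_{i-1})$, each with the strainer of a new compact set that contains $B_{i}$. Properties 1--3 hold. Since $R_{j+1}\subset R_{j}\cap \bigcup_{i}\partial B_{i}$, we get (\ref{measure}) for $j+1$.
\end{proof}

\section{The Proof of Limit Lemma \ref{limit}}\label{limit sect}

Let $U_{\mathrm{low}}$ be the union of the sets in $\cO_{0},\ldots ,\cO_{m-1}$, and let $U_{\mathrm{high}}$ be the union of those in $\cO_{m},\ldots ,\cO_{n}$. Choose an open $V$ with
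\begin{equation*}
V\cup U_{\mathrm{low}}=X\quad \text{and}\quad K:=\bar{V}\subset U_{\mathrm{high}}.
\end{equation*}

\begin{lemma}\label{detect}
If the $\varepsilon$ of Lemma \ref{cover} is small enough, then $H^{3}(X)\to H^{3}(K)$ is injective.
\end{lemma}

\begin{proof}
Embed $X$ in a Euclidean space as a neighborhood retract. For the given cover of $U_{\mathrm{low}}$, choose points $x_{O}\in O$ and a subordinate partition of unity $\{\phi_{O}\}$. When $\varepsilon$ is small, we can retract both the map $x\mapsto \sum \phi_{O}(x)x_{O}$ and its straight line homotopy to the inclusion. So up to homotopy, $U_{\mathrm{low}}\hookrightarrow X$ factors through the nerve of this cover. The nerve has dimension $\leq m-1$. Thus $H_{m}(U_{\mathrm{low}})\to H_{m}(X)$ is zero.

A class in $H^{3}(X)$ that vanishes on $K$ is represented by a cocycle that vanishes on all simplices in $V$. Represent $[X]$ by the sum of a chain in $V$ and a chain in $U_{\mathrm{low}}$. The cap product is then an $m$--cycle in $U_{\mathrm{low}}$, so it bounds in $X$. By Poincar\'{e} duality the class is zero.
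\end{proof}

Let $\mathcal{N}$ be the nerve of $\cO_{m}\sqcup \cdots \sqcup \cO_{n}$, and let $\cP$ be the disjoint union of the corresponding $\cP_{O}$. For a simplex $\sigma$, let $O_{\sigma}$ be the intersection of its vertices and $\cP_{\sigma}$ the union of their strainers. The vertices of $\sigma$ come from distinct families. Therefore $d:=\dim \sigma \leq 3$, the set $\cP_{\sigma}$ has at most $4n$ elements, and
\begin{equation}\label{top vertex}
\sigma \text{ has a vertex in }\cO_{j}\text{ for some }j\geq m+d.
\end{equation}

\begin{lemma}\label{frames}
There is a continuous $W:|\mathcal{N}|\to \mathrm{Hom}(\R^{m},\R^{\cP})$ of operator norm $\leq 1$ so that on each closed $d$--simplex $\sigma$, the image of $W$ lies in $\R^{\cP_{\sigma}}$ and
\begin{equation*}
W^{T}\Gamma_{x}W\geq 4^{-d-1}I\quad \text{for all }x\in O_{\sigma}.
\end{equation*}
\end{lemma}

\begin{proof}
We use induction over the skeleta. Suppose $W$ is given on $\partial \sigma$, which is empty if $d=0$. Extend it to a continuous $W_{0}:\sigma \to \mathrm{Hom}(\R^{m},\R^{\cP_{\sigma}})$ of norm $\leq 1$. Points with Euclidean tangent cone are dense in $X$. Let $\Gamma$ be the matrix $\Gamma_{x}$ on $\cP_{\sigma}$ at one such point of $O_{\sigma}$. It is a Gram matrix of unit vectors, and by Lemma \ref{cover}, $\Gamma_{x}=\Gamma +O(\delta)$ throughout $O_{\sigma}$.

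Let $\iota :\R^{j}\to \R^{\cP_{\sigma}}$ be the inclusion of the coordinates of the vertex in (\ref{top vertex}). Then $\iota^{T}\Gamma \iota =I+O(\delta)$. The noninjective maps have codimension $j-m+1>d$ in $\mathrm{Hom}(\R^{m},\R^{j})$. So there is a continuous family $A$ of injective maps, parameterized by $\sigma$, with $\Vert A-\iota^{T}\Gamma W_{0}\Vert \leq \delta$. Set
\begin{equation*}
W_{1}:=\iota A(A^{T}A)^{-1/2}.
\end{equation*}
This has norm $1$ and satisfies $W_{1}^{T}\Gamma W_{1}=I+O(\delta)$. Moreover, for each unit $\xi \in \R^{m}$,
\begin{equation*}
\langle W_{1}\xi ,\Gamma W_{0}\xi \rangle \geq \langle \xi ,(A^{T}A)^{1/2}\xi \rangle -\delta \geq -\delta .
\end{equation*}

By induction, $W_{0}^{T}\Gamma W_{0}\geq (4^{-d}-\delta)I$ on a neighborhood of $\partial \sigma$. Choose a continuous $s:\sigma \to [0,1]$ that is $0$ on $\partial \sigma$ and $1$ outside this neighborhood, and set $W:=(1-s)W_{0}+sW_{1}$. For $x\in O_{\sigma}$,
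\begin{equation*}
\langle W\xi ,\Gamma_{x}W\xi \rangle \geq (1-s)^{2}4^{-d}+s^{2}-O(\delta)\geq \tfrac{1}{2}4^{-d}-O(\delta)\geq 4^{-d-1}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Limit Lemma \ref{limit}]
Property 1 is Lemma \ref{detect}. Compose $W$ with the map $K\to |\mathcal{N}|$ given by a partition of unity. If $p\in \cP_{O}$, then the $p^{th}$ row of $W(x)$ vanishes for $x\notin O$. So
\begin{equation*}
H(x):=W(x)^{T}\Gamma_{x}W(x)\geq 4^{-4}I
\end{equation*}
is defined on $K$. Continuity of $W$ and Lemma \ref{angles} give $\limsup_{y\to x}\Vert H(y)-H(x)\Vert =O(\delta)$. A partition of unity then yields a continuous symmetric matrix $\tilde{H}=H+O(\delta)$.

Replace $W$ by $W\tilde{H}^{-1/2}G^{1/2}$, and let $W_{ip}$ be the $p^{th}$ entry of its $i^{th}$ column. The new matrix is bounded in terms of $n$ and has the same zero rows, so at most $4n$ rows are nonzero at any point. Properties 2 and 3 follow.

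To make the coefficients nonnegative, add to $\cP$ the reversed pair $\bar{p}=(a_{p}^{\prime},a_{p})$ of each $p$. Give $p$ the coefficient $\max \{W_{ip},0\}$ and $\bar{p}$ the coefficient $\max \{-W_{ip},0\}$. By (\ref{opposite}), $\Gamma_{x}(\bar{p},q)=-\Gamma_{x}(p,q)+O(\delta)$, so Property 3 persists with a larger $C(n)$.
\end{proof}

\section{A Regular Map with Three Dimensional Fibers}\label{regular sect}

We first recall Perelman's regular maps (\cite{Kap}, \S\S 5--6). On an Alexandrov space $Y$, consider finite sums $f=\sum c_{A}\dist_{A}$ with $c_{A}>0$ and $A$ closed. At a point $y$ outside the sets involved, put
\begin{equation*}
\langle df,df^{\prime}\rangle :=\sum c_{A}c_{A^{\prime}}^{\prime}\cos \dist \big( \Uparrow_{y}^{A},\Uparrow_{y}^{A^{\prime}}\big) .
\end{equation*}
A map $F=(f_{1},\ldots ,f_{l})$ with such components is \textbf{regular} at $y$ if $\langle df_{i},df_{j}\rangle <0$ for all $i\neq j$, and some $u\in \Sigma_{y}$ has $df_{i}(u)>0$ for all $i$. Lifting the sets $A$ to a nearby space gives a lift of $F$.

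\begin{theorem}[Perelman's Parameterized Stability Theorem]\label{param}
Let $Y_{\alpha}\to Y$ be a noncollapsing sequence of compact Alexandrov spaces with a common lower curvature bound, with Gromov--Hausdorff approximations $H_{\alpha}:Y\to Y_{\alpha}$. Let $F$ be regular at each point of a compact $P\subset Y$, with lifts $F_{\alpha}$. Then there are an open $U\supset P$ and, for large $\alpha$, open embeddings $\theta_{\alpha}:U\to Y_{\alpha}$ so that
\begin{equation*}
F_{\alpha}\circ \theta_{\alpha}=F\quad \text{and}\quad \sup_{U}\dist (\theta_{\alpha},H_{\alpha})\to 0.
\end{equation*}
\end{theorem}

See Theorem 7.8 of \cite{Kap}, together with the fiber preserving gluing of local embeddings in \S 4 of that paper (cf \cite{Yam}, \S 1). Our lifts will only be Lipschitz, but they will have the following property.

\begin{definition}\label{tame}
A map $F$ from a Riemannian manifold $Q$ to $\R^{l}$ is \textbf{tame} if there are continuous families of linear maps $D_{y}:T_{y}Q\to \R^{l}$ and $J_{y}:\R^{l}\to T_{y}Q$ with $D_{y}J_{y}=\id$, so that
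\begin{equation*}
u\longmapsto J_{y}\left( F(\exp_{y}u)-D_{y}u\right)
\end{equation*}
is $\frac{1}{2}$--Lipschitz on a ball about $0\in T_{y}Q$ whose radius is locally uniform in $y$.
\end{definition}

\begin{proposition}\label{regular}
There are a flat torus $T^{N}$, a continuous $t:K\to T^{N}$, and a map $F:X\times T^{N}\to \R^{m+N}$ with the following properties.
\begin{enumerate}
\item $F$ is regular on the graph $P$ of $t$.
\item There is a neighborhood $U_{0}$ of $P$ so that for all large $\alpha$, the lift $F_{\alpha}:M_{\alpha}\times T^{N}\to \R^{m+N}$ is tame on $(h_{\alpha}\times \id)(U_{0})$.
\end{enumerate}
\end{proposition}

\begin{proof}
The torus has one coordinate $t_{r}$ for each index $r=(i,p)$, so $N=m|\cP|$. Set $c=\frac{1}{2C}$, and choose $r_{0}>0$ so that $|xa_{p}|\geq r_{0}$ on the support of each $W_{ip}$. We will choose $\nu \in (0,\frac{1}{2})$ small in terms of $\delta$, $c$, and $N$, and then $\mu >0$ small in terms of $\nu$. Define
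\begin{equation*}
t_{ip}(x):=\max \{|xa_{p}|,r_{0}\}\sqrt{(cW_{ip}(x)+\nu)^{-2}-1}.
\end{equation*}
Choose $R$ so that all of these functions have values in $(0,R)$, and let $T^{N}=(\R/2R\Z)^{N}$. On $X\times (0,R)^{N}$, the components of $F$ are
\begin{align*}
f_{i}(y,t)&:=c^{-1}\sum_{p}\sqrt{|ya_{p}|^{2}+t_{ip}^{2}}+\nu \sum_{s}t_{s}, \\
\lambda_{r}(y,t)&:=(R-t_{r})+\mu \sum_{s}t_{s}.
\end{align*}
They are positive combinations of the distance functions from the closed sets $\{a_{p}\}\times \{t_{ip}=0\}$, $X\times \{t_{s}=0\}$, and $X\times \{t_{r}=R\}$.

In the derivative of $f_{i}$ along $X$, the coefficient of $d\,\dist_{a_{p}}$ is the continuous function
\begin{equation*}
w_{ip}(y,t):=c^{-1}|ya_{p}|\left( |ya_{p}|^{2}+t_{ip}^{2}\right)^{-1/2}.
\end{equation*}
The map $t(x)$ was chosen so that
\begin{equation}\label{weights}
|w_{ip}(x,t(x))-W_{ip}(x)|\leq \nu /c\quad \text{for }x\in K.
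\end{equation}
The derivatives $\partial f_{i}/\partial t_{s}$ are continuous and lie in $[\nu ,c^{-1}+\nu]$. They equal $\nu$ unless $s$ has the form $(i,p)$.

\medskip

\noindent \textbf{Obtuseness:} The tangent cone of a product is the product of the tangent cones, so each scalar product is the sum of an $X$--part and a Euclidean part. At a point of $P$, Limit Lemma \ref{limit} and (\ref{weights}) give, for $i\neq j$ and $r\neq s$,
\begin{align*}
\langle df_{i},df_{j}\rangle &\leq G_{ij}+O(\delta)+C^{\prime}\nu , \\
\langle df_{i},d\lambda_{r}\rangle &\leq -\nu +\mu N(c^{-1}+\nu), \\
\langle d\lambda_{r},d\lambda_{s}\rangle &=-2\mu +N\mu^{2}.
\end{align*}
Here $C^{\prime}$ depends only on $c$ and $N$, and the term $O(\delta)$ also absorbs the choices of directions. All three expressions are negative for our order of choices. We also arrange that $\mu N<1$.

\medskip

\noindent \textbf{A common increasing direction:} Fix $x\in K$, and put $\phi_{i}:=\sum_{p}W_{ip}(x)\,\dist_{a_{p}}$. For small $\tau >0$, form a broken geodesic from $x$ as follows. For each $q\in \cP$ in turn, move toward $a_{q}^{\prime}$ for the distance $\tau \sum_{j}W_{jq}(x)$. The total length is at most $mC\tau$. By first variation, (\ref{opposite}), and Lemma \ref{angles}, the derivative of $\phi_{i}$ on the $q^{th}$ leg is $\sum_{p}W_{ip}(x)\Gamma_{x}(p,q)+O(\delta)$. So the endpoint $y$ satisfies
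\begin{equation*}
\phi_{i}(y)-\phi_{i}(x)=\tau \Big( \sum_{j}G_{ij}+O(\delta)\Big) \geq \frac{\tau}{4}.
\end{equation*}
The $\phi_{i}$ are semiconcave near $x$. Hence for small $\tau$, the direction $u=\,\uparrow_{x}^{y}$ has $d\phi_{i}(u)\geq \frac{1}{5mC}$ for all $i$. By (\ref{weights}), $df_{i}(u,0)>0$. For small $\eta >0$, all of the $f_{i}$ and $\lambda_{r}$ therefore increase in the direction $(u,-\eta (1,\ldots ,1))$. This proves Property 1.

\medskip

\noindent \textbf{Tameness:} At almost every $(y,t)\in M_{\alpha}\times (0,R)^{N}$, the gradient of the lift of $f_{i}$ along $M_{\alpha}$ is
\begin{equation}\label{gradients}
-\sum_{p}w_{ip}(y,t)\uparrow_{y}^{a_{p}},
\end{equation}
where $w_{ip}$ is now computed in $M_{\alpha}$. Combine Limit Lemma \ref{limit}, Lemma \ref{angles}, (\ref{weights}), and the compactness of $P$. They give a neighborhood $U_{0}$ of $P$ so that for large $\alpha$, the following holds at every point of $(h_{\alpha}\times \id)(U_{0})$. The $m$ vectors (\ref{gradients}) have Gram matrix $G+O(\delta)$, and they change by $O(\delta)$ if the directions are chosen differently.

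Limits of segments are segments. So a partition of unity gives continuous vector fields $Z_{1},\ldots ,Z_{m}$ on this set, tangent to $M_{\alpha}$, that are within $O(\delta)$ of all choices of the vectors (\ref{gradients}). Put
\begin{equation*}
D(u,\dot{t}):=\Big( \big( \langle Z_{i},u\rangle +\textstyle\sum_{s}\frac{\partial f_{i}}{\partial t_{s}}\dot{t}_{s}\big)_{i},\ \big( d\lambda_{r}(\dot{t})\big)_{r}\Big) .
\end{equation*}
Since $\mu N<1$, the restriction of $D$ to $\mathrm{span}\{Z_{i}\}\oplus \R^{N}$ is an isomorphism. Let $J$ be its inverse. The norm of $J$ on $\R^{m}\times \{0\}$ is at most $2$. On a small ball, $F_{\alpha}\circ \exp -D$ is $O(\delta)$--Lipschitz, and its last $N$ components are constant. This proves Property 2.
\end{proof}

\section{The Kirby--Siebenmann Obstruction Vanishes}\label{KS sect}

Let $e$ and $e^{\prime}$ be open embeddings of a topological manifold $U$ into two smooth manifolds. Each gives the tangent microbundle of $U$ a vector bundle structure, and hence a stable PL structure. The two PL structures differ by a class
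\begin{equation*}
\kappa (e,e^{\prime})\in [U,Top/PL]=H^{3}(U;\Z_{2}).
\end{equation*}
We use the following facts from Essays IV and V of \cite{KS}.

\begin{itemize}
\item The class $\kappa$ is natural for restriction to open sets and for products with a smooth manifold. It does not change if $e$ or $e^{\prime}$ is moved through open embeddings.
\item It vanishes if the isomorphism of tangent microbundles induced by $e^{\prime}\circ e^{-1}$ is homotopic, through microbundle isomorphisms, to a linear one.
\item If $U$ is closed of dimension $\geq 5$, $e$ and $e^{\prime}$ are homeomorphisms, and $\kappa (e,e^{\prime})=0$, then $e^{\prime}\circ e^{-1}$ is isotopic to a PL homeomorphism.
\end{itemize}

We also use that $O(3)\to Top(3)$ is a weak homotopy equivalence. This is a consequence of Hatcher's proof of the Smale Conjecture (\cite{Hat}, and \cite{KS}, Essay V). With Kister's theorem (\cite{Kis}), it implies that every microbundle isomorphism between rank $3$ vector bundles over a smooth manifold is homotopic to a linear one.

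\begin{lemma}\label{three}
Let $F:Q\to \R^{l}$ and $F^{\prime}:Q^{\prime}\to \R^{l}$ be tame maps on Riemannian $(l+3)$--manifolds. If $\Phi :Q\to Q^{\prime}$ is a homeomorphism with $F^{\prime}\circ \Phi =F$, then the isomorphism of tangent microbundles induced by $\Phi$ is homotopic to a linear one.
\end{lemma}

\begin{proof}
In exponential coordinates, the isomorphism is the germ along the zero section of $\hat{\Phi}(u):=\exp_{\Phi (y)}^{-1}\Phi (\exp_{y}u)$. For $s\in [0,1]$ and small $u\in T_{y}Q$, set
\begin{equation*}
E_{s}(u):=u+sJ_{y}\left( F(\exp_{y}u)-F(y)-D_{y}u\right) .
\end{equation*}
On each fiber, $E_{s}$ fixes $0$ and differs from the identity by a $\frac{1}{2}$--Lipschitz map. So $E_{s}$ is a homotopy of microbundle automorphisms. It satisfies $E_{0}=\id$ and $D_{y}E_{1}(u)=F(\exp_{y}u)-F(y)$. Define $E_{s}^{\prime}$ on $TQ^{\prime}$ in the same way. Then $\hat{\Phi}$ is homotopic to $\Psi :=E_{1}^{\prime}\hat{\Phi}E_{1}^{-1}$, and $F^{\prime}\circ \Phi =F$ gives $D^{\prime}\Psi =D$.

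Use $J$ and $J^{\prime}$ to write $TQ=\ker D\oplus \R^{l}$ and $TQ^{\prime}=\ker D^{\prime}\oplus \R^{l}$. Then $\Psi (u,z)=(\psi (u,z),z)$. The maps
\begin{equation*}
\Psi_{s}(u,z):=(\psi (u,sz),z),\qquad s\in [0,1],
\end{equation*}
preserve the zero section, and are continuous and injective on a common neighborhood of it. By Invariance of Domain, they form a homotopy of microbundle isomorphisms. Finally, $\Psi_{0}$ is the sum of $\id_{\R^{l}}$ and a microbundle isomorphism between the rank $3$ bundles $\ker D$ and $\Phi^{\ast}\ker D^{\prime}$. The latter is homotopic to a linear isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PL}]
For $n\leq 3$, homeomorphic manifolds are PL homeomorphic (\cite{Moi}). For $n=4$, the manifolds are eventually diffeomorphic (\cite{PW4}). So let $n\geq 5$.

Take $F$, $t$, and $P$ from Proposition \ref{regular}. Apply Theorem \ref{param} with $Y=X\times T^{N}$ and $H_{\alpha}=h_{\alpha}\times \id$. After shrinking $U$, the map $F_{\alpha}$ is tame on $\theta_{\alpha}(U)$ for all large $\alpha$. We have $\dim Y=(m+N)+3$ and $F_{\beta}\circ (\theta_{\beta}\circ \theta_{\alpha}^{-1})=F_{\alpha}$. So Lemma \ref{three} gives $\kappa (\theta_{\alpha},\theta_{\beta})=0$ for all large $\alpha$ and $\beta$.

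Choose an open $U^{\prime}$ with $P\subset U^{\prime}\Subset U$. The embeddings $H_{\alpha}^{-1}\circ \theta_{\alpha}$ of $U$ into the fixed topological manifold $Y$ converge uniformly to the inclusion. By Theorem 5.1 of Edwards and Kirby \cite{EK}, an embedding close enough to the inclusion can be deformed through embeddings to one that is the identity on $\bar{U}^{\prime}$. Thus for large $\alpha$, $\theta_{\alpha}|_{U^{\prime}}$ is isotopic to $H_{\alpha}|_{U^{\prime}}$ through open embeddings. If $\mathrm{pr}:U^{\prime}\to X$ is the projection, it follows that
\begin{equation*}
\mathrm{pr}^{\ast}\kappa (h_{\alpha},h_{\beta})=\kappa (H_{\alpha},H_{\beta})|_{U^{\prime}}=\kappa (\theta_{\alpha},\theta_{\beta})|_{U^{\prime}}=0.
\end{equation*}
Pulling back by $x\mapsto (x,t(x))$ shows that $\kappa (h_{\alpha},h_{\beta})$ vanishes on $K$. By Limit Lemma \ref{limit}, it is zero. So $h_{\beta}\circ h_{\alpha}^{-1}$ is isotopic to a PL homeomorphism.
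\end{proof}

\part{Instability in Dimension Seven}\label{part2}

In Section \ref{path sect} we prove Theorem \ref{path}. A generating exotic diffeomorphism of $\Sp^{6}$ is induced by a gauge transformation of $\Sp^{6}\times \Sp^{3}$. We deform the round metric to a quotient metric whose curvature stays positive along a path from the flat connection to its gauge transform. In Section \ref{spindle sect} we run the resulting path of metrics along a thin neck, shrink the neck to a point, and obtain Theorem \ref{spindle}.

\section{Paths of Positively Curved Metrics on the Six Sphere}\label{path sect}

Write $g\sim g^{\prime}$ if $g$ and $g^{\prime}$ are joined by a smooth path of metrics with $\sec >0$. Paths can be reparameterized to be constant near their ends, so this relation is transitive.

\subsection{Dur\'{a}n's Diffeomorphism}

The group $\Sp^{3}$ of unit quaternions acts on $\Sp^{6}\subset \mathrm{Im}\,\mathbb{H}\oplus \mathbb{H}$ by $\gamma \cdot (p,w)=(\gamma p\bar{\gamma},\gamma w\bar{\gamma})$. The points $\pm o=(0,\pm 1)$ are fixed. We use polar coordinates $[0,\pi]\times \Sp^{5}$ about $o$, with radial coordinate $r$. The Killing field of $\xi \in \mathrm{Im}\,\mathbb{H}$ on the unit sphere $\Sp^{5}$ has length $\leq 2|\xi|$.

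Call a smooth map $b:\Sp^{6}\to \Sp^{3}$ \textbf{equivariant} if $b(\gamma \cdot x)=\gamma b(x)\bar{\gamma}$. In that case
\begin{equation*}
\sigma_{b}(x):=b(x)^{-1}\cdot x
\end{equation*}
is a diffeomorphism with inverse $x\mapsto b(x)\cdot x$. Thus equivariant homotopies of $b$ give isotopies of $\sigma_{b}$ (cf \cite{DR}).

\begin{theorem}[Dur\'{a}n, Mendoza, Rigas \cite{DMR}, see also \cite{ADPR}]\label{duran}
The formula $b(p,w)=\frac{w}{|w|}e^{\pi p}\frac{\bar{w}}{|w|}$ extends to a smooth equivariant map $\Sp^{6}\to \Sp^{3}$, and $\sigma_{b}$ generates $\pi_{0}\,\mathrm{Diff}^{+}(\Sp^{6})\cong \Z_{28}$.
\end{theorem}

Note that $b(-o)=1$. Precompose $b$ with a smooth map that changes only $r$, is the identity near $o$, and sends $\{r\geq \frac{1}{2}\}$ to $-o$. Linear interpolation in $r$ is a smooth equivariant homotopy from this map to the identity. So we may assume that
\begin{equation}\label{support}
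b=1\text{ on }\{r\geq \tfrac{1}{2}\},
\end{equation}
and $\sigma :=\sigma_{b}$ is still a generator.

\subsection{Quotient Metrics}

The action $\gamma \star (x,q)=(\gamma \cdot x,\gamma q)$ on $\Sp^{6}\times \Sp^{3}$ is free. Its quotient map is $\Pi (x,q)=q^{-1}\cdot x\in \Sp^{6}$. By equivariance of $b$, the gauge transformation $\beta (x,q)=(x,b(x)q)$ commutes with $\star$ and satisfies
\begin{equation}\label{gauge}
\Pi \circ \beta =\sigma \circ \Pi .
\end{equation}
Let $\theta_{0}=q^{-1}dq$ and $\theta_{s}=(1-s)\theta_{0}+s\beta^{\ast}\theta_{0}$ for $s\in [0,1]$. These are $\star$--invariant connection forms for the principal action of $\Sp^{3}$ by right multiplication. By (\ref{support}), they coincide over $\{r\geq \frac{1}{2}\}$.

\begin{definition}
A \textbf{profile} is a smooth $f:[0,\ell]\to \R$, $\ell >1$, so that $f^{\prime \prime}<0$ on $(0,\ell)$, $f(r)=\sin r$ on $[0,1]$, and $f(r)=\lambda \sin \frac{\ell -r}{\lambda}$ near $\ell$ for some $\lambda >0$.
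\end{definition}

A profile has $f>0$ and $|f^{\prime}|<1$ on $(0,\ell)$. So $g_{f}=dr^{2}+f^{2}g_{\Sp^{5}}$ is a smooth, positively curved metric on a $6$--sphere. We identify this sphere with $\Sp^{6}$ by a change of the radial coordinate that is the identity on $[0,1]$ and a translation near $\ell$. Then
\begin{equation}\label{profile round}
g_{f}\sim \rd .
\end{equation}
Indeed, rescale until $\ell =\pi$, and then interpolate linearly between the warping function and $\sin$. This preserves strict concavity, smoothness, and positive curvature at the poles. The path ends at the pullback of $\rd$ by a radial diffeomorphism, which is isotopic to the identity.

Given a profile $f$ and a smooth positive function $\rho =\rho (r)$ on the sphere, let $g(f,\rho ,s)$ be the metric on $\Sp^{6}$ that makes $\Pi$ a Riemannian submersion from
\begin{equation}\label{total}
\left( \Sp^{6}\times \Sp^{3},\ g_{f}+\rho^{2}|\theta_{s}|^{2}\right) .
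\end{equation}
By O'Neill's formula, $g(f,\rho ,s)$ has $\sec >0$ wherever the $\Pi$--horizontal planes of (\ref{total}) have positive curvature. Since $\beta$ pulls the metric (\ref{total}) for $s=0$ back to the one for $s=1$, (\ref{gauge}) gives
\begin{equation}\label{ends}
g(f,\rho ,1)=\sigma^{\ast}g(f,\rho ,0).
\end{equation}

The next two lemmas follow \cite{HLY}. The first is proven in the appendix.

\begin{lemma}[Connection Lemma]\label{connection}
There is a $\Lambda \geq 1$, depending only on $b$, so that the following holds for all sufficiently small $\varepsilon >0$. If $\rho =\varepsilon +\varepsilon^{3}\Lambda \cos r$ on $[0,1]$, then (\ref{total}) has $\sec >0$ over $\{r\leq 1\}$ for all $s\in [0,1]$.
\end{lemma}

\begin{lemma}\label{flat}
Suppose that on $(0,\ell)$,
\begin{equation*}
|\rho^{\prime}|\leq 1,\qquad -f^{\prime \prime}\rho^{3}>4f^{3}\rho^{\prime \prime},\qquad (1-f^{\prime 2})\rho^{3}>8f^{3}f^{\prime}\rho^{\prime}.
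\end{equation*}
Then $g(f,\rho ,0)$ has $\sec >0$. In particular, this holds if $\rho$ is constant.
\end{lemma}

\begin{proof}
For $s=0$, (\ref{total}) is the doubly warped product $dr^{2}+f^{2}g_{\Sp^{5}}+\rho^{2}g_{\Sp^{3}}$. Over the poles, the horizontal planes are tangent to the totally geodesic slices $(\Sp^{6},g_{f})\times \{q\}$, so they have positive curvature.

Elsewhere, the $\star$--Killing field of $\xi$ has an $\Sp^{5}$--component of length $\leq 2f|\xi|$ and an $\Sp^{3}$--component of length $\rho |\xi|$. So the horizontal vectors are the vectors $c\,\partial_{r}+Y+LY$, where $Y$ is tangent to $\Sp^{5}$ and $L$ is a linear map to $T\Sp^{3}$ of norm $\leq 2f/\rho$. A horizontal plane has a basis $\{c\,\partial_{r}+Y+LY,\ Z+LZ\}$ with $Y\perp Z$, $|Z|=1$, and $(c,Y)\neq 0$. Its unnormalized curvature is
\begin{multline*}
c^{2}\Big( -\frac{f^{\prime \prime}}{f}-\frac{\rho^{\prime \prime}}{\rho}|LZ|^{2}\Big) +\frac{1-f^{\prime 2}}{f^{2}}|Y|^{2} \\
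-\frac{f^{\prime}\rho^{\prime}}{f\rho}\left( |Y|^{2}|LZ|^{2}+|LY|^{2}\right) +\frac{1-\rho^{\prime 2}}{\rho^{2}}|LY\wedge LZ|^{2}.
\end{multline*}
The bound on $L$ and our hypotheses make this positive.
\end{proof}

\subsection{The Choice of Profile}

The Connection Lemma prescribes a large slope for $\varepsilon^{-3}\rho$, and this slope has to return to $0$ at the far pole. A long thin profile allows this.

\begin{lemma}\label{profile}
Given $\Lambda \geq 1$, there are a profile $f$ and a smooth $u:[0,\ell]\to \R$ so that $u=\Lambda \cos r$ on $[0,1]$, $u$ is constant near $\ell$, and on $(0,\ell)$,
\begin{equation}\label{fu}
-f^{\prime \prime}>8f^{3}u^{\prime \prime}\quad \text{and}\quad 1-f^{\prime 2}>16f^{3}f^{\prime}u^{\prime}.
\end{equation}
\end{lemma}

\begin{proof}
Set $\lambda =\frac{1}{100\Lambda}$. Choose a smooth $\zeta :(0,1)\to (0,1)$ with $\zeta^{\prime}<0$ so that
\begin{equation*}
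\zeta (y)=\sqrt{1-y^{2}/\lambda^{2}}\text{ for }y\leq \tfrac{\sqrt{3}}{2}\lambda ,\qquad \zeta (\lambda)=\lambda ,\qquad \zeta (y)=\sqrt{1-y^{2}}\text{ near }1.
\end{equation*}
Let $f=\sin r$ until just after $r=\frac{\pi}{2}$. Continue it by solving $f^{\prime}=-\zeta (f)$ until it reaches $0$, at $r=\ell$. On this stretch $f^{\prime \prime}=\zeta (f)\zeta^{\prime}(f)<0$, and $f=\lambda \sin \frac{\ell -r}{\lambda}$ for $\ell -r\leq \frac{\pi}{3}\lambda$. So $f$ is a profile. By separating the cases $f\geq \lambda$ and $f\leq \lambda$, we see that
\begin{equation*}
f^{3}|f^{\prime}|\leq \lambda \quad \text{wherever }f^{\prime}\leq 0.
\end{equation*}

Let $I=[\ell -\frac{\pi}{3}\lambda ,\ell -\frac{\pi}{4}\lambda]$. Its length exceeds $\lambda /5$. So we can extend $\Lambda \cos r$ from $[0,1]$ to a smooth $u$ with $-\Lambda \leq u^{\prime}\leq 0$ everywhere, $u^{\prime \prime}\leq 0$ to the left of $I$, $u^{\prime \prime}\leq 5\Lambda /\lambda$ on $I$, and $u^{\prime}=0$ to the right of $I$.

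The first inequality of (\ref{fu}) needs to be checked only on $I$. There $-f^{\prime \prime}\geq \frac{1}{2\lambda}$, while $8f^{3}u^{\prime \prime}\leq 40\Lambda \lambda^{2}<1$. The second needs to be checked only where $f^{\prime}<0$ and $u^{\prime}<0$. There $1-f^{\prime 2}\geq \frac{1}{2}$, while $16f^{3}f^{\prime}u^{\prime}\leq 16\lambda \Lambda <\frac{1}{2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{path}]
Take $\Lambda$ from Lemma \ref{connection}, and then $f$ and $u$ from Lemma \ref{profile}. For $\tau \in [0,1]$, set $\rho_{\tau}=\varepsilon +\tau \varepsilon^{3}u$. Choose $\varepsilon$ so small that Lemma \ref{connection} applies, $|\rho_{\tau}^{\prime}|\leq 1$, and $\rho_{\tau}^{3}\geq \frac{1}{2}\varepsilon^{3}$. By (\ref{fu}), each $\rho_{\tau}$ satisfies the hypotheses of Lemma \ref{flat}.

For constant $\rho$, the metric dual to $g(f,\rho ,0)$ is $g_{f}^{-1}+\rho^{-2}\sum_{a}K_{a}\otimes K_{a}$, where the $K_{a}$ are the Killing fields of $i$, $j$, and $k$. Letting $\rho^{-2}$ run from $0$ to $\varepsilon^{-2}$ gives $g_{f}\sim g(f,\rho_{0},0)$. With (\ref{profile round}) and the path $\rho_{\tau}$, we get
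\begin{equation*}
\rd \sim g(f,\rho_{1},0).
\end{equation*}

The map $\Pi$ preserves $r$. So by Lemma \ref{connection}, each $g(f,\rho_{1},s)$ has $\sec >0$ on $\{r\leq 1\}$. On $\{r\geq \frac{1}{2}\}$ it equals $g(f,\rho_{1},0)$, so it has $\sec >0$ there too. By (\ref{ends}),
\begin{equation*}
\rd \sim g(f,\rho_{1},0)\sim g(f,\rho_{1},1)=\sigma^{\ast}g(f,\rho_{1},0)\sim \sigma^{\ast}\rd .
\end{equation*}
The set of $\varphi$ with $\varphi^{\ast}\rd \sim \rd$ is closed under composition and isotopy. It contains $\sigma$, so by Theorem \ref{duran} it contains $\mathrm{Diff}^{+}(\Sp^{6})$.
\end{proof}

\section{From Paths to Suspensions}\label{spindle sect}

Slowly varying cross sections are a familiar device for lower Ricci curvature bounds (\cite{PerRic}, \cite{CN}). They also work for sectional curvature, provided we accept a small cone angle.

\begin{lemma}[Neck Lemma]\label{neck}
Let $\{h_{\tau}\}_{\tau \in [0,1]}$ be a smooth path of metrics with $\sec >0$ on a closed manifold. For all sufficiently small $\eta ,\lambda >0$, the metric
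\begin{equation*}
dt^{2}+F(t)^{2}h_{\eta \log t},\qquad F(t)=\lambda \sqrt{t},\qquad 1\leq t\leq e^{1/\eta},
\end{equation*}
has $\sec >0$.
\end{lemma}

\begin{proof}
Below, $c_{0}$ and $C$ are positive constants that depend only on the path. The shape operator of a level of $t$ is
\begin{equation*}
S=\frac{1}{2t}I+\frac{\eta}{t}P,\qquad P:=\tfrac{1}{2}h_{\tau}^{-1}\partial_{\tau}h_{\tau}.
\end{equation*}
The radial curvature operator is therefore
\begin{equation*}
-\partial_{t}S-S^{2}=t^{-2}\left( \tfrac{1}{4}I-\eta^{2}(\partial_{\tau}P+P^{2})\right) .
\end{equation*}
By the Codazzi equation, the curvature components with exactly one radial entry are bounded by $C\eta /(tF)$. By the Gauss equation, planes tangent to a level have curvature at least $c_{0}F^{-2}-Ct^{-2}\geq (c_{0}-C\lambda^{2})F^{-2}$.

Every plane has an orthonormal basis $\{c\,\partial_{t}+Y,Z\}$ with $Y\perp Z$ tangent to a level. Its curvature is at least
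\begin{equation*}
\Big( \frac{1}{4}-C\eta^{2}\Big) \frac{c^{2}}{t^{2}}-2C\eta \frac{|c|}{t}\frac{|Y|}{F}+(c_{0}-C\lambda^{2})\frac{|Y|^{2}}{F^{2}}.
\end{equation*}
This is positive when $\eta$ and $\lambda$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spindle}]
Each homotopy $7$--sphere is diffeomorphic to a twisted sphere $\mathbb{D}^{7}\cup_{\varphi}\mathbb{D}^{7}$ with $\varphi \in \{\id ,\sigma ,\ldots ,\sigma^{27}\}$ (\cite{KM} and Theorem \ref{duran}). For each such $\varphi$, take a path $h_{\tau}$ from Theorem \ref{path} that is constant near its ends. Fix $\eta$ and $\lambda <1$ so that the Neck Lemma holds for all $28$ paths. Set
\begin{equation*}
T:=e^{1/\eta}\quad \text{and}\quad a:=F^{\prime}(T)\in (0,1).
\end{equation*}

Near $t=1$ the neck is $dt^{2}+F^{2}\rd$, and $0<F^{\prime}(1)<1$. Continue $F$ to the left with $F^{\prime \prime}<0$, so that it equals $\sin (t-t_{0})$ near its zero $t_{0}$. This caps off the neck. The result is a positively curved $7$--disk whose metric near the boundary is $dt^{2}+F^{2}\varphi^{\ast}\rd$.

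Multiply all lengths in this disk by a small $\varepsilon$, so that $\sec \geq 2$. Near the boundary $t=\varepsilon T$, the new warping function $F_{\varepsilon}(t)=\varepsilon F(t/\varepsilon)$ solves
\begin{equation}\label{ode}
F_{\varepsilon}^{\prime \prime}+k_{\varepsilon}F_{\varepsilon}=0,
\end{equation}
where $k_{\varepsilon}(t)=\frac{1}{4t^{2}}$. Extend $k_{\varepsilon}$ to a smooth nonincreasing function that is $1$ for $t\geq \varepsilon T+\varepsilon^{2}$. Continue $F_{\varepsilon}$ by (\ref{ode}) up to the first zero of $F_{\varepsilon}^{\prime}$, and enlarge the disk by the corresponding cylinder with metric $dt^{2}+F_{\varepsilon}^{2}\varphi^{\ast}\rd$.

On this cylinder the radial curvature is $k_{\varepsilon}\geq 1$. The function $F_{\varepsilon}^{2}+F_{\varepsilon}^{\prime 2}$ starts at $a^{2}+O(\varepsilon^{2})<1$, and its derivative is $2F_{\varepsilon}F_{\varepsilon}^{\prime}(1-k_{\varepsilon})\leq 0$. So the tangential curvature $(1-F_{\varepsilon}^{\prime 2})/F_{\varepsilon}^{2}$ is also $\geq 1$. Hence the enlarged disk $D_{\varphi}^{\varepsilon}$ has $\sec \geq 1$.

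On $[\varepsilon T,\varepsilon T+\varepsilon^{2}]$ we have $k_{\varepsilon}F_{\varepsilon}=O(\varepsilon^{-1})$, so $F_{\varepsilon}^{\prime}$ changes by $O(\varepsilon)$. Beyond this interval, therefore,
\begin{equation*}
F_{\varepsilon}(t)=a_{\varepsilon}\sin (t+t_{\varepsilon}),\qquad \text{where }a_{\varepsilon}\to a\text{ and }t_{\varepsilon}\to 0\text{ as }\varepsilon \to 0.
\end{equation*}

The function $F_{\varepsilon}$ is the same for all $\varphi$, and the sine is even about its maximum. So gluing $D_{\varphi}^{\varepsilon}$ to $D_{\id}^{\varepsilon}$ by the boundary isometry $\varphi$ gives a smooth metric with $\sec \geq 1$ on $\mathbb{D}^{7}\cup_{\varphi}\mathbb{D}^{7}$. Remove the two disks $\{t<\varepsilon T+\varepsilon^{2}\}$, whose diameters and volumes tend to $0$. What remains is isometric to
\begin{equation*}
\left( [s_{\varepsilon},\pi -s_{\varepsilon}]\times \Sp^{6},\ dt^{2}+a_{\varepsilon}^{2}\sin^{2}t\ \rd \right) ,\qquad s_{\varepsilon}\to 0.
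\end{equation*}
The statements about the limit, the volumes, and the diameters follow.
\end{proof}

\section{Appendix: The Connection Lemma}

\begin{proof}[Proof of Lemma \ref{connection}]
We work over $\{r\leq 1\}$, where the base has constant curvature $1$, and write $\theta$ for $\theta_{s}$. Assume that $\Lambda \varepsilon^{2}\leq 1$. Since $\cos 1>\frac{1}{2}$,
\begin{equation}\label{rho}
\varepsilon \leq \rho \leq 2\varepsilon ,\qquad |\nabla \rho |\leq \varepsilon ,\qquad -\rho^{-1}\mathrm{Hess}\,\rho \geq \tfrac{1}{4}\Lambda \varepsilon^{2}.
\end{equation}
The curvature $\Omega$ of $\theta$ and its covariant derivative are bounded uniformly in $s$. All constants below depend only on these bounds. In particular, they do not depend on $\Lambda$ or $\varepsilon$.

Let $e^{i}$ be an orthonormal coframe of the base, whose connection forms $\bar{\omega}_{ij}$ vanish at the point under consideration. Let $\theta^{a}$ be the components of $\theta$ in the standard basis of $\mathrm{Im}\,\mathbb{H}$, and put $e^{a}=\rho \theta^{a}$. Let $c_{abc}$ be the alternating symbol, and sum over repeated indices. With $\Omega^{a}=\frac{1}{2}\Omega_{ij}^{a}e^{i}\wedge e^{j}$, we have
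\begin{equation*}
d\theta^{a}=\Omega^{a}-c_{abc}\theta^{b}\wedge \theta^{c}\qquad \text{and}\qquad d\Omega_{ij}^{a}=\Omega_{ij;k}^{a}e^{k}-2c_{abc}\Omega_{ij}^{c}\theta^{b},
\end{equation*}
the latter over the chosen point. The solution of $de^{A}=-\omega_{AB}\wedge e^{B}$, $\omega_{AB}=-\omega_{BA}$, is
\begin{equation*}
\omega_{ij}=\bar{\omega}_{ij}-\frac{\rho}{2}\Omega_{ij}^{a}e^{a},\qquad \omega_{ai}=\rho_{i}\theta^{a}+\frac{\rho}{2}\Omega_{ij}^{a}e^{j},\qquad \omega_{ab}=-c_{abc}\theta^{c}.
\end{equation*}
Assume further that $\Lambda \varepsilon \leq 1$. Then $|\nabla \rho |\leq \varepsilon^{2}$, so $\omega_{ai}=O(\varepsilon)$ in the orthonormal coframe. The curvature forms $\Theta_{AB}=d\omega_{AB}+\omega_{AC}\wedge \omega_{CB}$ satisfy
\begin{align*}
\Theta_{ab}&=\rho^{-2}e^{a}\wedge e^{b}-c_{abc}\Omega^{c}-\omega_{ai}\wedge \omega_{bi}, \\
\Theta_{ai}&=-\frac{\rho_{ij}}{\rho}e^{a}\wedge e^{j}-\frac{1}{2}c_{abc}\Omega_{ij}^{c}e^{b}\wedge e^{j} \\
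&\quad +\rho_{i}\Omega^{a}+\frac{1}{2}\left( \rho_{k}\Omega_{ij}^{a}+\rho \,\Omega_{ij;k}^{a}\right) e^{k}\wedge e^{j}+\frac{\rho}{2}\Omega_{ij}^{b}\,\omega_{aj}\wedge e^{b},
\end{align*}
and the restriction of $\Theta_{ij}$ to $\ker \theta$ is $e^{i}\wedge e^{j}+O(\varepsilon^{2})$.

Let $z$ be a decomposable bivector. Write $z=z_{1}+z_{2}+z_{3}$, where the three summands have the components $z^{ij}$, $z^{ai}$, and $z^{ab}$. The Pl\"{u}cker relation $z^{ai}z^{bj}-z^{aj}z^{bi}=z^{ab}z^{ij}$ gives
\begin{equation*}
c_{abc}\Omega_{ij}^{c}z^{ai}z^{bj}=\tfrac{1}{2}c_{abc}\Omega_{ij}^{c}z^{ab}z^{ij}=O(|z_{1}||z_{3}|).
\end{equation*}
With this and (\ref{rho}), the formulas above give the following bounds for the curvature $\mathcal{R}$, viewed as a symmetric form on bivectors:
\begin{align*}
\mathcal{R}(z_{1},z_{1})&\geq (1-C\varepsilon^{2})|z_{1}|^{2}, & |\mathcal{R}(z_{1},z_{2})|&\leq C\varepsilon |z_{1}||z_{2}|, \\
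\mathcal{R}(z_{2},z_{2})&\geq \left( \tfrac{\Lambda}{4}-C\right) \varepsilon^{2}|z_{2}|^{2}-C|z_{1}||z_{3}|, & |\mathcal{R}(z_{1},z_{3})|&\leq C|z_{1}||z_{3}|, \\
\mathcal{R}(z_{3},z_{3})&\geq \left( \tfrac{1}{4}\varepsilon^{-2}-C\varepsilon^{2}\right) |z_{3}|^{2}, & |\mathcal{R}(z_{2},z_{3})|&\leq C\varepsilon^{2}|z_{2}||z_{3}|.
\end{align*}
Put $x_{1}=|z_{1}|$, $x_{2}=\varepsilon |z_{2}|$, and $x_{3}=|z_{3}|/\varepsilon$. Then
\begin{equation*}
\mathcal{R}(z,z)\geq x_{1}^{2}-2Cx_{1}x_{2}+\left( \tfrac{\Lambda}{4}-C\right) x_{2}^{2}+\tfrac{1}{4}x_{3}^{2}-O(\varepsilon)\left( x_{1}^{2}+x_{2}^{2}+x_{3}^{2}\right) .
\end{equation*}
Fix $\Lambda \geq 1$ with $\frac{\Lambda}{4}-C>C^{2}$. The right side is then positive definite for all sufficiently small $\varepsilon$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADPR} U. Abresch, C. Dur\'{a}n, T. P\"{u}ttmann, and A. Rigas, \emph{Wiedersehen metrics and exotic involutions of Euclidean spheres}, J. Reine Angew. Math. \textbf{605} (2007).

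\bibitem{BHS} H. Bass, A. Heller, and R. Swan, \emph{The Whitehead group of a polynomial extension}, Publ. Math. IH\'{E}S \textbf{22} (1964).

\bibitem{BGP} Y. Burago, M. Gromov, and G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys \textbf{47} (1992).

\bibitem{CN} T. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem{DMR} C. Dur\'{a}n, A. Mendoza, and A. Rigas, \emph{Blakers--Massey elements and exotic diffeomorphisms of $S^{6}$ and $S^{14}$ via geodesics}, Trans. Amer. Math. Soc. \textbf{356} (2004).

\bibitem{DPR} C. Dur\'{a}n, T. P\"{u}ttmann, and A. Rigas, \emph{An infinite family of Gromoll--Meyer spheres}, Arch. Math. \textbf{95} (2010).

\bibitem{DR} C. Dur\'{a}n and A. Rigas, \emph{Equivariant homotopy and deformations of diffeomorphisms}, arXiv:0708.1577.

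\bibitem{EK} R. Edwards and R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971).

\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Flo} L. Flower, \emph{On the uniqueness of Ricci flows from certain Alexandrov spaces}, arXiv:2610.03129.

\bibitem{GM} D. Gromoll and W. Meyer, \emph{An exotic sphere with nonnegative sectional curvature}, Ann. of Math. \textbf{100} (1974).

\bibitem{GPW} K. Grove, P. Petersen, and J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology}, Invent. Math. \textbf{99} (1990); erratum, \textbf{104} (1991).

\bibitem{GS} K. Grove and K. Shiohama, \emph{A generalized sphere theorem}, Ann. of Math. \textbf{106} (1977).

\bibitem{GW} K. Grove and F. Wilhelm, \emph{Metric constraints on exotic spheres via Alexandrov geometry}, J. Reine Angew. Math. \textbf{487} (1997).

\bibitem{Hat} A. Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^{3})\simeq O(4)$}, Ann. of Math. \textbf{117} (1983).

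\bibitem{HLY} Y.-H. He, Z. Liu, and S.-T. Yau, \emph{Positive sectional curvature on all smooth $7$--spheres}, arXiv:2609.29426.

\bibitem{HM} M. Hirsch and B. Mazur, \emph{Smoothings of Piecewise Linear Manifolds}, Ann. of Math. Studies \textbf{80}, 1974.

\bibitem{Kap} V. Kapovitch, \emph{Perelman's stability theorem}, Surveys in Differential Geometry \textbf{XI} (2007), 103--136.

\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. \textbf{77} (1963).

\bibitem{KS} R. Kirby and L. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Studies \textbf{88}, 1977.

\bibitem{Kis} J. Kister, \emph{Microbundles are fibre bundles}, Ann. of Math. \textbf{80} (1964).

\bibitem{KMS} K. Kuwae, Y. Machigashira, and T. Shioya, \emph{Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces}, Math. Z. \textbf{238} (2001).

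\bibitem{Moi} E. Moise, \emph{Geometric Topology in Dimensions 2 and 3}, Springer, 1977.

\bibitem{Per} G. Perelman, \emph{Alexandrov's spaces with curvatures bounded from below II}, preprint, 1991.

\bibitem{PerRic} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. \textbf{30}, 1997.

\bibitem{PW3} C. Pro and F. Wilhelm, \emph{Diffeomorphism stability and codimension three}, J. Geom. Anal. \textbf{31} (2021).

\bibitem{PW4} C. Pro and F. Wilhelm, \emph{Stability, finiteness and dimension four}, arXiv:2006.02450.

\bibitem{Spe} L. Speran\c{c}a, \emph{Pulling back the Gromoll--Meyer construction and models of exotic spheres}, arXiv:1010.6039.

\bibitem{Yam} T. Yamaguchi, \emph{Collapsing $4$--manifolds under a lower curvature bound}, arXiv:1205.0323.

\end{thebibliography}

\end{document}
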